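\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
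\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\inv}{inv}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\title{\LARGE\scshape The Hasse principle for quartic del Pezzo\\ surfaces over $\Q$ with trivial Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We shall prove the following two conjectures over the field of rational numbers. The first is part of the conjecture of Colliot-Th\'el\`ene and Sansuc on rational surfaces. The second is stated in \cite[\S16]{CSS}.

\begin{conjecture}\label{c1}
A smooth intersection of two quadrics $X\subset\bbP^4_k$ over a number field $k$ satisfies the Hasse principle whenever $\Br k\to\Br X$ is surjective.
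\end{conjecture}

\begin{conjecture}\label{c2}
A smooth intersection of two quadrics $X\subset\bbP^n_k$, $n\geq5$, over a number field $k$ satisfies the Hasse principle.
\end{conjecture}

Let $f$ be the quintic whose roots give the singular quadrics containing a surface $X$ as in \eqref{c1}. That conjecture has been established in the following cases:
\begin{itemize}
\item[(a)] $X$ contains a conic (Salberger \cite{Sb1}, \cite[1.5]{Sb2});
\item[(b)] $f$ has Galois group $A_5$ or $S_5$, and several further cases, assuming Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups of elliptic curves (Wittenberg \cite{Wi}, after \cite{SD}, \cite{CSkS}, \cite{BS});
\item[(c)] $f$ is irreducible or completely split, assuming the finiteness of Tate--Shafarevich groups of Jacobians of genus two (Morgan and Skorobogatov \cite{MS});
\item[(d)] $k=\Q$ and $X$ belongs to certain families in which $f$ has at least three rational roots (Colliot-Th\'el\`ene and Skorobogatov \cite{CSk}).
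\end{itemize}
Conjecture \eqref{c2} is proved for $n\geq8$ in \cite{CSS}, for $n=7$ in \cite{HB} and for $n=6$ in \cite{P6}. Salberger \cite{Sb2} deduced it from (a) for threefolds containing a conic.

The proof of (d) uses Swinnerton-Dyer's method, in which one looks for a locally soluble curve of genus one on $X$ whose Jacobian has a small Selmer group. The two hypotheses of (b) are replaced by the theorem of Green, Tao and Ziegler and by OpenAI's converse theorems for elliptic curves over $\Q$ \cite{OA}. This requires a pencil whose singular fibres are all rational, and no such pencil is known on a general surface. Our main result has no condition on $f$ and no unproved hypothesis.

\begin{theorem}\label{main}
Let $X\subset\bbP^4_\Q$ be a smooth intersection of two quadrics such that $\Br\Q\to\Br X$ is surjective. If $X$ has points over $\mathbb R$ and over every $\Q_p$, then $X$ has a rational point and satisfies weak approximation.
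\end{theorem}

The condition on the Brauer group holds whenever $f$ is irreducible. Taking hyperplane sections therefore gives:

\begin{theorem}\label{main5}
Every smooth intersection of two quadrics in $\bbP^n_\Q$, $n\geq5$, satisfies the Hasse principle.
\end{theorem}

Theorem \eqref{main} is false without a condition on $\Br X$, by an example of Birch and Swinnerton-Dyer. We do not treat surfaces with non-constant Brauer classes, nor other ground fields.

It is enough to find a point on $X$ over a field of odd degree, and we find one over a totally real field $F$ of degree $81$. There are three steps.

In \S2 we prove that certain elliptic curves over totally real fields, with a point of order two and a minimal $2$-Selmer group, have rank one. Over $\Q$ much more is proved in \cite{OA} (see also \cite{BT}), but we do not use those results. We consider the Heegner points on all quadratic twists at once and show that the least divisible one lies on the untwisted curve. Reading such leading terms from Galois representations is an idea of Ono and Skinner \cite{OS}, and we reduce Heegner points at an inert prime as in \cite{BD}.

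In \S3 we construct fields over which the required cases of Schinzel's hypothesis hold. Replacing that hypothesis by the choice of a closed point of large degree is Salberger's device \cite{Sb1}. Here the conditions to be met depend on the units and class group of the residue field, so the field has to be chosen first. We choose it at random, using \cite{HSV}, \cite{LS} and a second moment argument of the kind used by Skorobogatov and Sofos \cite{SS}.

In \S4 we construct a rational family of hyperplane sections of $X$ whose Jacobians have a point of order two. We then apply Swinnerton-Dyer's method to it over $F$.

\section{Elliptic curves with a point of order two}

Let $F\neq\Q$ be a totally real field of odd degree and $G=\Gal(\bar F/F)$. We write $\chi_\alpha\colon G\to\F_2$ for the character of $F(\sqrt\alpha)$ and $\Fr_\fq\in G$ for a Frobenius element at $\fq$. Let
\[
E\colon\ y^2=x(x^2+ax+b),\qquad \Delta=a^2-4b,\qquad T=(0,0).
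\]
For $x\in H^1(F,E[2])$, let $\bar x\colon G\to\F_2$ be its image under $E[2]\to E[2]/\langle T\rangle$. The Kummer class $t$ of $T$ has $\bar t=\chi_b$. An element $\sigma\in G$ acts trivially on $E[2]$ if and only if $\chi_\Delta(\sigma)=0$, and then $x(\sigma)\in E[2]$ is well defined. Moreover,
\begin{equation}\label{sq}
x(\sigma^2)=\bar x(\sigma)T\qquad\text{if }\chi_\Delta(\sigma)=1.
\end{equation}
We write $\Sel$ for $2$-Selmer groups.

\begin{theorem}\label{conv}
Suppose that the following conditions hold:
\begin{itemize}
\item[(i)] $E$ is modular;
\item[(ii)] $\Sel(E)$ has a basis $t,c$;
\item[(iii)] $\chi_\Delta$ and $\chi_b$ are linearly independent, the image of the $2$-adic representation of $E$ contains $-1$, and $\bar c$ does not factor through this image.
\end{itemize}
Then $E(F)$ has rank one and maps onto $\Sel(E)$.
\end{theorem}

By (ii) and the Cassels--Tate pairing, the $2^\infty$-Selmer group has corank one. The $2$-parity theorem for curves with a $2$-isogeny \cite{DD} shows that $E$ has root number $-1$. Let $S_0$ be the set of primes dividing $2$ or the conductor. Twisting by a totally positive (resp.\ totally negative) number which is a square at $S_0$ preserves (resp.\ changes) the root number.

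We use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH} on quadratic twists with finitely many prescribed local components. If one such twist has root number $1$, then infinitely many have non-zero central value. If all have root number $-1$, then infinitely many have a simple central zero. We may thus choose a totally negative $D$, a square at $S_0$, such that $A=E^D$ has $L(A,1)\neq0$ and $\chi_D$ ramifies at a prime outside $S_0$. The group $A(F)$ is then finite \cite[Theorem A]{Zh}.

Let $S\supset S_0$ be a finite set of primes which generates the narrow class group and contains the primes ramified in $F(\sqrt D)$. Let $\cN\subset F^\times/F^{\times2}$ be the group of totally positive classes which are squares at $S$. The conductor $\ff(n)$ of $\chi_n$ is squarefree, is prime to $S$, and determines $n\in\cN$. The product formula for Hilbert symbols gives
\begin{equation}\label{prod}
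\sum_{\fq\mid\ff(n)}\chi(\Fr_\fq)=0
\end{equation}
for each quadratic character $\chi$ which ramifies only at places where $n$ is a square. Put $K_n=F(\sqrt{Dn})$, so that $E^n(F)$ is the anti-invariant part of $A(K_n)$. The group $\Sel(E^n)\subset H^1(F,E[2])$ has the same local conditions as $\Sel(E)$ away from $\ff(n)$. The Kummer class of $T$ on $E^n$ is $t_n=t+\chi_nT$, and $E^n(F)[2^\infty]=\langle T\rangle$.

Let $\bbA$ be the ring of finite adeles of $F$ and $Z=\bbA^\times$. For $v\in S$ fix anticommuting elements $w_v,j_v\in\GL_2(F_v)$ with $w_v^2=D$. We consider compact open subgroups $U=\prod U_v$ of $\GL_2(\bbA)$ with $U_v=\GL_2(O_v)$ for $v\notin S$. For $v\in S$ we take $U_v$ normalised by $j_v$, and so small that its image in $\mathrm{PGL}_2(F_v)$ is torsion-free and $-w_v$ is not $U_v$-conjugate to $w_v$. Let $Y$ be the Shimura curve of level $UZ$ for the quaternion algebra ramified exactly at all real places but one.

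The $\Gal(\bar F/K_n)$-orbits of points of $Y$ with complex multiplication by $K_n$ correspond to the $U$-conjugacy classes of embeddings $K_n\otimes\bbA\to M_2(\bbA)$. Call an orbit \emph{admissible} if for each $v\in S$ the image of $K_n\otimes F_v$ is $U_v$-conjugate to $F_v[w_v]$. Outside $S$ an admissible orbit is determined by its conductor $\fc$, an ideal prime to $S$. At each $v\in S$ there are two possibilities, exchanged by $j_v$.

Suppose that $\pi\colon Y\to A$ is an $F$-morphism with
\begin{equation}\label{pi}
\pi\circ j_v=s_v\pi\quad(v\in S,\ s_v=\pm1),\qquad \pi\circ T_\fq=a_\fq(A)\pi\quad(\fq\notin S).
\end{equation}
Let $z\in A(K_n)$ be the sum of $\pi$ over an admissible orbit of conductor $\fc$. Then $y(n,\fc)=z-\bar z\in E^n(F)$ is well defined up to sign. Put $y(n)=y(n,(1))$.

\begin{lemma}\label{heeg}
The point $y(n,\fc)$ is an integer multiple of $y(n)$. It is an even multiple if $\fc$ is a prime not dividing $\ff(n)$. One can choose $U$ and $\pi$ so that some $y(n)$ has infinite order.
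\end{lemma}

\begin{proof}
The first two statements follow from the norm relations. The operator $T_\fq$ takes an orbit of conductor $\fc$ to the sum of an orbit of conductor $\fc\fq$ and a combination of orbits of conductor dividing $\fc$. No unit indices occur, since $U_v$ is small for $v\in S$. In particular $\pm y(n,\fq)$ equals $a_\fq(A)y(n)$ if $\fq$ is inert in $K_n$ and $(a_\fq(A)-2)y(n)$ if it splits. Finally $a_\fq(A)$ is even, because $A$ has a point of order two.

By \cite{FH} there is $n\in\cN$ for which $L(A/K_n,s)=L(A,s)L(E^n,s)$ has a simple zero at $s=1$. At each finite place either $K_n$ splits or $A$ is a twist of a curve with good reduction. So the local toric functionals exist on $\GL_2(F_v)$. By the Gross--Zagier formula \cite[Theorems 1.2, 1.3]{YZZ}, averaging over the conjugates of a CM point is then a non-zero functional on the space of parametrisations of $A$, taken with rational coefficients and at all levels. Choose the CM point with local embeddings onto $F_v[w_v]$ for $v\in S$. The space is spanned by translates, at places outside $S$, of vectors which are spherical outside $S$ and are eigenvectors of the $j_v$. A multiple of one of these vectors is therefore a morphism satisfying \eqref{pi} for which some $z$ has infinite order. As $A(F)$ is finite, $z-\bar z$ has infinite order, and hence so has $y(n)$.
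\end{proof}

Fix such a $\pi$ and replace it by $2\pi$. Let $e\geq1$ be the largest integer such that $y(n)\in2^eE^n(F)$ for all $n\in\cN$. Write $y(n)=2^eQ_n$ and let $\kappa_n\in\Sel(E^n)$ be the Kummer class of $Q_n$. It is well defined modulo $t_n$, and
\begin{equation}\label{some}
\kappa_n\notin\langle t_n\rangle\quad\text{for some }n\in\cN.
\end{equation}
We shall show that this $n$ must be $1$.

Put $M=e+|S|+2$. Let $\ell\notin S$ be a prime such that $\Fr_\ell$ acts as $-1$ on $A[2^M]$, let $\Sigma=S\cup\{\ell\}$, and let $\lambda\colon E[2]\to\F_2$ be a non-zero linear form. Define
\[
\beta(n)=\lambda(\kappa_n(\Fr_\ell))\ \text{ if $\ell$ is inert in $K_n$},\qquad \beta(n)=0\ \text{ otherwise}.
\]
In the first case $\Fr_\ell$ acts trivially on $E^n[2^M]$, so that $t_n(\Fr_\ell)=0$.

\begin{lemma}\label{hecke}
Suppose that $\beta(n_1)\neq0$. Then there exist a finite commutative $\F_2$-algebra $R$, a linear form $\Lambda\colon R\to\F_2$ whose kernel contains no non-zero ideal, a locally constant map $\sigma\mapsto h_\sigma$ from $G$ to $R$ whose image generates $R$, and a finite set $\Sigma'$ of primes not dividing $\ff(n_1)$, such that:
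\begin{itemize}
\item[(a)] $h_\sigma h_\tau=h_{\sigma\tau}+h_{\sigma\tau^{-1}}$, $\ h_{\sigma\tau}=h_{\tau\sigma}$ and $h_{\sigma^2}=0$;
\item[(b)] $h_{\sigma\iota}=h_\sigma$ if $\iota$ lies in an inertia group at a prime outside $\Sigma$;
\item[(c)] if $\fa$ is a squarefree ideal prime to $\Sigma\cup\Sigma'$, then $\Lambda\big(\prod_{\fq\mid\fa}h_{\Fr_\fq}\big)$ equals $\beta(n)$ when $\fa=\ff(n)$ for some $n\in\cN$, and is zero otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Reduction modulo $\ell$.} Let $B$ be the quaternion algebra ramified exactly at $\ell$ and the real places. Put $\hat B=B\otimes\bbA$, and let $U'\subset\hat B^\times$ be obtained from $U$ on replacing $U_\ell$ by the unit group of the maximal order of $B_\ell$. Choose in this order a unit $w_\ell$ and a uniformiser $j_\ell$ which anticommute. Then $-w_\ell$ is not $U'_\ell$-conjugate to $w_\ell$. Put $s_\ell=-1$. The group $B^\times/F^\times$ acts freely on $\hat B^\times/U'Z$ on the left, and the $j_v$, $v\in\Sigma$, generate a group $J\cong(\Z/2)^\Sigma$ acting on the right.

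We use the standard description of supersingular reduction (\cite[\S11]{Ca}, \cite[\S3]{CV}). The supersingular points of $Y$ modulo $\ell$ form the set $\mathcal X=B^\times\backslash\hat B^\times/U'Z$, compatibly with the Hecke action away from $\ell$, and Frobenius acts on them as $j_\ell$. Let $K_n\subset B$, and let $\Omega$ be an orbit of $(K_n\otimes\bbA)^\times$ on $\hat B^\times/U'Z$. Consider the Galois orbit of CM points which has conductor prime to $\ell$ and the same local embeddings as $\Omega$ away from $\ell$. Its reduction is, with multiplicities, the image of $K_n^\times\backslash\Omega$ or of $K_n^\times\backslash\Omega j_\ell$. We apply the words admissible and conductor to $\Omega$ as well. The admissible $\Omega$ of a given conductor are permuted simply transitively by $J$.

For $g\in\mathcal X$, the point $(1-\Fr_\ell)\pi(g)$ lies in $A'(\F_\ell)$, where $\F_\ell$ is the residue field and $A'$ is the quadratic twist of the reduction of $A$. Compose the Kummer map $A'(\F_\ell)\to A'[2^M]$ with a lift $A'[2^M]\to\Z/2^M$ of $\lambda$, and call the result $\tilde\lambda$. The function $g\mapsto\tilde\lambda((1-\Fr_\ell)\pi(g))$ transforms under $j_v$ by $s_v$. Lift it to $\Z$ and sum its translates by $J$ with these signs. We obtain $\psi\colon\mathcal X\to\Z$ with $\psi(gj_v)=s_v\psi(g)$ and
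\begin{equation}\label{toric}
\psi(\Omega):=\sum_{g\in K_n^\times\backslash\Omega}\psi(g)\equiv\pm2^{|\Sigma|}\tilde\lambda(y(n,\fc))\pmod{2^M}
\end{equation}
for admissible $\Omega$ of conductor $\fc$. Thus $\psi(\Omega)/2^{e+|\Sigma|}$ is an integer, and it is congruent to $\beta(n)$ modulo $2$ if $\fc=(1)$.

An element of $B^\times$ inducing complex conjugation on $K_n$ takes $\Omega$ to $\Omega\prod_{v\in\Sigma} j_v$. Since $\psi(\Omega)\neq0$ for some $\Omega$, it follows that $\prod_{v\in\Sigma}s_v=1$.

\emph{A central character.} Consider the compact group
\[
Z_1=\prod_{v\nmid\ff(n_1)}\{\pm1\}\times\prod_{v\mid\ff(n_1)}O_v^\times\subset Z.
\]
By Chevalley's theorem \cite{Ch}, the closure of $O_F^\times$ in $Z$ is its profinite completion, and it still embeds when finitely many places are omitted. So $Z_1$ meets the closure of $F^\times$ in $\{\pm1\}$. Extend the character of $Z_1$ given by the $s_v$ and take the $2$-primary part. We get a character $\omega$ of $Z/F^\times$ of $2$-power order, unramified at the primes dividing $\ff(n_1)$, with $\omega_v(-1)=s_v$ for $v\in\Sigma$ and $\omega_v(-1)=1$ otherwise. Let $\Sigma'$ be the set of primes outside $\Sigma$ where $\omega$ ramifies. For $v\in\Sigma'$ choose a character $\xi_v$ of $O_v^\times$ with $\xi_v^2=\omega_v$. Fix $\bar\Q\subset\bar\Q_2$. The values of $\omega$ and the $\xi_v$ generate over $\Z_2$ a discrete valuation ring $\cO$ with residue field $\F_2$. Let $\varpi$ be a uniformiser.

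\emph{A trace.} For $\fa$ prime to $\Sigma\cup\Sigma'$, define $\phi_\fa=\prod\phi_v$ on $\hat B^\times$ as follows. Here $z\in F_v^\times$, and $\phi_v$ vanishes at all elements not listed.
\begin{itemize}
\item For $v\in\Sigma$: $\phi_v(zu(w_v+x)u^{-1})=\omega_v(z)$ for $u\in U'_v$ and $x$ in a fixed small non-zero ideal of $O_v$.
\item For $v\in\Sigma'$: $\phi_v(zg)=\omega_v(z)\xi_v(\det g)$ for $g\in\GL_2(O_v)$.
\item For the other $v$: $\phi_v(zg)=\omega_v(z)$ for $g\in M_2(O_v)$ with $v(\det g)=v(\fa)$.
\end{itemize}
In the first case $z$ is determined by the element, since $-w_v$ is not $U'_v$-conjugate to $w_v$. The function $\phi_\fa$ is locally constant, has compact support modulo $Z$, and is invariant under conjugation by $U'$. Conjugation by $j_v$ multiplies it by $s_v$. Put
\[
W(\fa)=2^{1-e-2|\Sigma|}\sum_{g\in\mathcal X}\psi(g)\sum_{\gamma\in B^\times/F^\times}\phi_\fa(g^{-1}\gamma g).
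\]

We first group the terms by conjugacy classes in $B^\times/F^\times$. If $\gamma$ contributes, then $F(\gamma)=K_n$ for some $n\in\cN$. Its centraliser is $K_n^\times/F^\times$ if $\Tr\gamma\neq0$, and contains this group with index two if $\Tr\gamma=0$. So the class of $\gamma$ contributes to the double sum the quantity
\[
\sum_\Omega\phi_\fa(g_\Omega^{-1}\gamma g_\Omega)\,\psi(\Omega)\qquad(g_\Omega\in\Omega)
\]
in the first case, and half of it in the second. Only admissible $\Omega$ occur, and the summand is invariant under $J$. By \eqref{toric} this quantity lies in $2^{e+2|\Sigma|}\cO$. Hence $W(\fa)\in\cO$, and only the classes of trace zero matter modulo $\varpi$.

There is one such class for each $n$ with $\ell$ inert in $K_n$. An admissible orbit of conductor $\fc$ contributes to it exactly when $\fa=\ff(n)\fb^2$ with $\fc\mid\fb$. The non-zero values of $\phi_\fa$ are congruent to $1$ modulo $\varpi$. For squarefree $\fa$ and $\fq\nmid\fa$, Lemma \eqref{heeg} now gives
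\begin{equation}\label{W}
W(\fa\fq^2)\equiv W(\fa)\equiv
\begin{cases}\beta(n)&\text{if }\fa=\ff(n),\ n\in\cN,\\ 0&\text{otherwise}\end{cases}
\pmod\varpi.
\end{equation}

On the other hand, let $\phi_\fa$ act by convolution on the functions on $B^\times\backslash\hat B^\times$ with central character $\omega^{-1}$. It acts as $\phi_{(1)}T_\fa$, where $T_\fa$ is the Hecke operator and $\phi_{(1)}$ has finite rank. Up to a constant factor, $W(\fa)$ is the trace of this operator followed by multiplication by $\psi$. Therefore
\[
W(\fa)=\sum_ic_i\,a_i(\fa),\qquad c_i\in\bar\Q,
\]
where the $a_i$ are the eigenvalue systems of the finitely many automorphic representations not killed by $\phi_{(1)}$. By the Jacquet--Langlands correspondence and \cite{Ta} there are representations $\rho_i\colon G\to\GL_2(\bar\Q_2)$, unramified outside $\Sigma\cup\Sigma'$, with
\[
\Tr\rho_i(\Fr_\fq)=a_i(\fq),\qquad \det\rho_i(\Fr_\fq)=a_i(\fq)^2-a_i(\fq^2)=\omega(\fq)^{-1}N\fq .
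\]
(A one-dimensional automorphic representation gives a sum of two characters.) At $v\in\Sigma'$ each of the automorphic representations becomes unramified after twisting by a Hecke character. So inertia acts by scalars, and these are square roots of values of $\omega_v^{-1}$, hence lie in $\cO^\times$. We enlarge on this point below.

Let $\tilde R$ be the $\cO$-algebra generated by the tuples $h_\sigma=(\Tr\rho_i(\sigma))_i$, and put $\Lambda((x_i)_i)=\sum c_ix_i$. The algebra $\tilde R$ is finite over $\cO$, and the common determinant of the $\rho_i$ takes values in $1+\varpi\cO$. By \eqref{W}, Chebotarev's theorem and continuity, $\Lambda(\tilde R)\subset\cO$ and $\Lambda(h_\sigma^2\tilde R)\subset\varpi\cO$. Let $R$ be the quotient of $\tilde R$ by the largest ideal which $\Lambda$ maps into $\varpi\cO$. Then (a) follows from the trace identities for $2\times2$ matrices, and (c) from \eqref{W}.

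For (b), note that at $v\in\Sigma'$ each of our automorphic representations has a vector on which $\GL_2(O_v)$ acts by $\xi_v^{-1}\circ\det$. One Hecke character extending $\xi_v$ therefore serves for all $i$. So an element of inertia acts in every $\rho_i$ by the same scalar in $1+\varpi\cO$.
\end{proof}

In the situation of \eqref{hecke}, let $N$ be the open normal subgroup of all $\nu\in G$ with $h_{\sigma\nu}=h_\sigma$ for every $\sigma$. Let $G_0$ be the common kernel of the quadratic characters unramified at the primes outside $\Sigma$ if $\chi_D(\Fr_\ell)=1$, and outside $S$ otherwise.

\begin{claim}\label{rules}
\begin{itemize}
\item[(i)] Suppose that $\beta(n)=0$ whenever $\ff(n)$ has at most two prime factors, one of which has a Frobenius element in a given neighbourhood of $\sigma$. Then $h_\sigma=0$.
\item[(ii)] If $h_\sigma=0$, then $\sigma^2\in N$.
\item[(iii)] If $\Lambda(h_\sigma)=0$ for all $\sigma\in G_0$, then $n_1=1$.
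\end{itemize}
\end{claim}

\begin{proof}
By (a), each non-empty product of elements $h_\tau$ is a sum of such elements. In (i), property (c) and Chebotarev's theorem give $\Lambda(h_\sigma)=\Lambda(h_\sigma h_\tau)=0$ for all $\tau$. So $\Lambda$ kills the ideal $h_\sigma R$. Part (ii) follows from $h_{\tau\sigma}h_\sigma=h_{\tau\sigma^2}+h_\tau$. By (c) and \eqref{prod}, $\Lambda(h_\sigma)=0$ for $\sigma\notin G_0$. So in (iii) $\Lambda$ kills every non-empty product, and (c) forces $\ff(n_1)=(1)$.
\end{proof}

We now apply this to three kinds of primes $\ell$.

\begin{claim}\label{step1}
For each $n$, one of $\kappa_n$ and $\kappa_n+t_n$ belongs to $\Sel(E)$.
\end{claim}

\begin{proof}
Let $F_1$ be the extension of $F(E[2^M])$ cut out by $c$. Take $\ell$ with $\Fr_\ell$ trivial on $F_1$ and $\chi_D(\Fr_\ell)=1$, and take any $\lambda$. Then $\beta(n)=0$ whenever
\begin{equation}\label{incl}
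\Sel(E^n)\subset\Sel(E)+\langle t_n\rangle.
\end{equation}
We show that $\beta$ vanishes identically. Suppose that $\beta(n_1)\neq0$, so that $n_1\neq1$.

For $x\in\Sel(E^n)$, the sum of the local Tate pairings of $c$ and $x$ is zero. This reads
\[
\sum_{\fq\mid\ff(n)}\langle c(\Fr_\fq),x(\iota_\fq)\rangle=0,
\]
where $\iota_\fq$ generates tame inertia, $x(\iota_\fq)$ is fixed by $\Fr_\fq$, and $\langle\ ,\ \rangle$ is the Weil pairing. It follows that $x$ or $x+t_n$ is unramified at $\ff(n)$, and so that \eqref{incl} holds, in two cases. The first is $\ff(n)=\fq\fq'$ with $\chi_\Delta=\bar c=1$ on both Frobenius elements. The second is $\ff(n)=\fq$ with $\chi_\Delta(\Fr_\fq)=0$ and $c(\Fr_\fq)=T$.

Choose $\tau$ with $\chi_\Delta(\tau)=\bar c(\tau)=1$. The first case, together with \eqref{prod} and \eqref{rules}(i), gives $h_\tau=0$. Hence $\tau^2\in N$, while $c(\tau^2)=T$ by \eqref{sq}. If $\sigma\in G_0$, then $c$ takes the value $T$ on $\sigma$ or on $\sigma\tau^2$. So $\Lambda(h_\sigma)=0$ by the second case. This contradicts \eqref{rules}(iii).

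Now let $n\neq1$. By Chebotarev's theorem we have shown that the homomorphism $\kappa_n$ on $\Gal(\bar F/F_1(\sqrt n))$ vanishes wherever $\chi_D=1$. The character $\chi_D$ is non-trivial on this group, since it ramifies at a prime of $S\setminus S_0$. So $\kappa_n$ vanishes on the whole group. Its restriction to $F_1$ is $G$-equivariant and therefore equals $0$ or $\chi_nT$. Thus $\kappa_n$ or $\kappa_n+t_n$ is unramified outside $S_0$, and this class lies in $\Sel(E)$.
\end{proof}

For $n\neq1$ we normalise $\kappa_n$ to lie in $\Sel(E)$. At a prime dividing $\ff(n)$ the local conditions for $E$ and $E^n$ have zero intersection \cite[2.11]{MR}. Hence
\begin{equation}\label{triv}
\text{$\kappa_n$ is locally trivial at each prime dividing $\ff(n)$.}
\end{equation}

\begin{claim}\label{step2}
If $n_1\neq1$, then $\kappa_{n_1}\notin\{c,c+t\}$.
\end{claim}

\begin{proof}
Suppose otherwise. By (iii) and a comparison of ramification, there is $\ell$ such that $\Fr_\ell$ is trivial on $E[2^M]$ and has $\chi_D=\bar c=1$ and $\chi_{n_1}=0$. Take $\lambda$ with kernel $\langle T\rangle$. Then $\beta(n_1)\neq0$, and $\beta(n)\neq0$ implies $\kappa_n\in\{c,c+t\}$. By \eqref{triv} and \eqref{rules}(i), $h_\sigma=0$ in each of the cases
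\[
\text{(A)}\quad\bar c(\sigma)=1,\ \chi_b(\sigma)=0;\qquad\qquad
\text{(B)}\quad\chi_\Delta(\sigma)=0,\ c(\sigma)\notin\{0,t(\sigma)\}.
\]
Choose $\tau$ satisfying (A) with $\chi_\Delta(\tau)=1$. Then $\tau^2\in N$, $c(\tau^2)=T$ and $t(\tau^2)=0$.

Put $H=\ker\chi_\Delta$ and $H_0=H\cap\ker\chi_b$. If $\sigma\in H\setminus H_0$, then $t(\sigma)\neq T$, so $\sigma$ or $\sigma\tau^2$ satisfies (B). Thus $h_\sigma=0$ and $\sigma^2\in N$ for all $\sigma\in H\setminus H_0$. Such an element then acts by inversion on the image of $H_0$ in $G/N$, so this image is abelian. It is generated by elements satisfying (A), whose squares lie in $N$. Hence the image of $H$ in $G/N$ is an elementary abelian $2$-group.

The squares in $G/N$ are now the elements $\sigma\cdot\tau\sigma\tau^{-1}$ with $\sigma\in H$, and these form a subgroup. The quotient by this subgroup has exponent two and is unramified outside $\Sigma$ by \eqref{hecke}(b). So each $\sigma\in G_0$ is a square modulo $N$, and $h_\sigma=0$ by \eqref{hecke}(a). This contradicts \eqref{rules}(iii).
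\end{proof}

\begin{claim}\label{step3}
If $n_1\neq1$, then $\kappa_{n_1}\neq t$.
\end{claim}

\begin{proof}
Suppose otherwise. Take $\ell$ such that $\Fr_\ell$ acts as $-1$ on $E[2^M]$ and has $\chi_D=0$ and $\chi_{n_1}=1$. Then $t(\Fr_\ell)=T$. Take $\lambda$ with $\lambda(T)=1$, so that $\beta(n_1)\neq0$. If $\beta(n)\neq0$, then $n\neq1$, and $\kappa_n=t$ by \eqref{step2}. Hence $h_\sigma=0$ if $\chi_b(\sigma)=1$, and also if $\chi_\Delta(\sigma)=0$ and $t(\sigma)\neq0$. Choose $\tau$ with $\chi_\Delta(\tau)=\chi_b(\tau)=1$. Then $\tau^2\in N$ and $t(\tau^2)=T$. For $\sigma\in G_0$ one of $t(\sigma)$, $t(\sigma\tau^2)$ is non-zero, so $h_\sigma=0$. This again contradicts \eqref{rules}(iii).
\end{proof}

Thus $\kappa_n=0$ for all $n\neq1$. By \eqref{some}, the Kummer classes $\kappa_1$ and $t$ generate $\Sel(E)$, which proves \eqref{conv}.

\section{Number fields of large odd degree}

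Let $\Phi_1,\dots,\Phi_r\in\Q[s]$ be distinct monic irreducible polynomials of total degree $D\geq2$, and let $n>2D$ be odd. Let $\vartheta_i$ be a root of $\Phi_i$, put $k_i=\Q(\vartheta_i)$, and let $k_0$ be a finite Galois extension of $\Q$ containing the $k_i$. Let $S$ be a finite set of primes containing those which are at most $2nD$ or ramify in $k_0$. We assume that $\prod\Phi_i$ has $S$-integral coefficients and $S$-unit discriminant, and that no $\vartheta_i$ is integral at any prime above $S$.

For a number field $F$, let $V\subset F^\times/F^{\times2}$ be the finite group of classes with even valuation outside $S$. A \emph{condition} is a pair $(\Phi_i,\sigma)$ with $\sigma\in\Gal(k_0F(\sqrt V)/Fk_i)$.

\begin{theorem}\label{fields}
Let $B_0>0$. There is a totally real field $F=\Q(\tau)$ of degree $n$, linearly disjoint from $k_0$ and with $\tau$ integral at $S$, which has the following property. For any list of at most $2\dim V+r$ conditions there is $b\in\Z$ such that:
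\begin{itemize}
\item[(i)] all conjugates of $\tau+b$ exceed $B_0$;
\item[(ii)] outside $S$, the numerator of the ideal $(\Phi_i(\tau+b))$ is a product of distinct primes, namely one prime $w$ for each condition $(\Phi_i,\sigma)$ in the list and exactly one further prime;
\item[(iii)] for each such $w$, the prime of $Fk_i$ above $w$ which divides $\tau+b-\vartheta_i$ has $\sigma$ as a Frobenius element.
\end{itemize}
\end{theorem}

Let $\mathcal P(H)$ be the set of primitive $P\in\Z[x]$ of degree $n$, with coefficients at most $H$ in absolute value and leading coefficient prime to $S$. We take for $\tau$ a root of some $P\in\mathcal P(H)$, and write $\mathcal M$ for the Galois closure of $k_0F(\sqrt V)$ over $\Q$. Put $\mathcal L=\log H$. Implied constants may depend on the fixed data.

\begin{lemma}\label{cheb}
There are constants $A$ and $C$ such that, for large $H$, there are $\gg H^{n+1}$ polynomials $P\in\mathcal P(H)$ with the following properties. The roots of $P$ are real and at most $\mathcal L$ in absolute value, the Galois group of $P$ over $k_0$ is $S_n$, and $|V|\leq C$. Each element of $\Gal(\mathcal M/\Q)$ is a Frobenius element for at least $\mathcal L^2$ primes $p\leq\mathcal L^A$.
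\end{lemma}

\begin{proof}
By the squarefree sieve of \cite{BSW} (see \cite[\S3.2]{HSV}), there are $\gg H^{n+1}$ polynomials in $\mathcal P(H)$ with real roots and squarefree discriminant. All but $o(H^{n+1})$ of them have Galois group $S_n$ over $k_0$ and roots bounded by $\mathcal L$. By \cite[Theorem 2]{HSV}, $|\mathrm{Cl}(F)[2]|$ has bounded average over the binary forms of odd degree $n$ and given signature which define maximal orders. So we may impose $|V|\leq C$ and retain $\gg H^{n+1}$ polynomials. Then $\mathcal M$ has bounded degree and discriminant $H^{O(1)}$.

Let $K\subset\mathcal M$ be Galois over $\Q$. We claim that $K$ is unramified outside $S$ or $\sqrt{\disc P}\in Kk_0'$, where $k'_0$ is obtained from $k_0$ by adjoining the square roots of the rational $S$-units. We may assume that $P$ has group $S_n$ over $k_0'$. The norms of the elements of $V$ are squares in $k'_0$. Hence the kernel of $\Gal(\mathcal M/k'_0)\to S_n$ is a sum of copies of the $(n-1)$-dimensional constituent of $\F_2^n$, which is simple and non-trivial because $n$ is odd. A normal subgroup of $\Gal(\mathcal M/k_0')$ which maps onto $S_n$ is therefore the whole group, and any other normal subgroup maps into $A_n$. This proves the claim.

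We now use \cite[\S1.2]{LS}. If $A$ is large enough, then all but $O(H^{1/2})$ Galois fields $K$ of bounded degree and discriminant $H^{O(1)}$ satisfy, uniformly,
\[
\sum_{p\leq x}\chi(\Fr_p)=o(x/\log x),\qquad x=\mathcal L^A,
\]
for each non-trivial faithful irreducible character $\chi$ of $\Gal(K/\Q)$. The finitely many such fields unramified outside $S$ satisfy this as well. By the claim, any other exceptional field lies in $\mathcal M$ for only $O(1)$ values of the squarefree integer $\disc P$, and so for $O(H^n)$ polynomials. We discard these. The estimate then holds for all non-trivial irreducible characters of $\Gal(\mathcal M/\Q)$, and orthogonality completes the proof.
\end{proof}

Let $\fd_i$ be the denominator ideal of $\vartheta_i$. For $b\in\Z$, the ideal $\fa_i(P,b)=P(\vartheta_i-b)\fd_i^n$ of $k_i$ is integral and prime to $S$. For primitive $P$, its norm equals the norm of the numerator of $(\Phi_i(\tau+b))$ outside $S$, since both are given by the same resultant.

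\begin{lemma}\label{primes}
Fix $A$. All but $o(H^{n+1})$ polynomials $P\in\mathcal P(H)$ have the following property. Let $m\leq\mathcal L^A$ be squarefree and prime to $S$, and let $b_0\in\Z$. Suppose that each prime factor of $m$ divides $\prod_iN\fa_i(P,b_0)$ exactly once. Then there is $b\equiv b_0\pmod{m^2}$, $b\geq\mathcal L^2$, such that for each $i$ the part of $N\fa_i(P,b)$ prime to $m$ is a prime number.
\end{lemma}

\begin{proof}
Put $z=\mathcal L^{7A+2r+4}$ and $B=z^u$, with $u$ a large constant. Fix $m$, the class of $b_0$ modulo $m^2$, and a class of polynomials modulo $m_1=m^2\prod_{p\in S}p$ for which the hypothesis holds. We average over all $P$ in this class with coefficients at most $H$. The variable $b$ runs over the integers in $[B,2B]$ congruent to $b_0$ modulo $m^2$. The part $\fm_i$ of $\fa_i(P,b)$ above $m$ is then constant. Put $\fb_i=\fa_i(P,b)\fm_i^{-1}$.

Let $\nu_i(P,b)$ be $\log N\fb_i$ if $N\fb_i$ is prime, and zero otherwise. Let $\rho_i$ be the residue of $\zeta_{k_i}$ at $1$. Let $\nu_i^\flat(P,b)$ be $\rho_i^{-1}\prod_{\fp\mid p\leq z}(1-1/N\fp)^{-1}$ if $N\fb_i$ has no prime factor $p\leq z$, and zero otherwise. Both functions are $O(\mathcal L)$.

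For primitive $P$ and $p\nmid m_1$, at most $nD<p/2$ classes $b$ modulo $p$ make $\prod N\fb_i$ divisible by $p$. For $u$ large, the fundamental lemma of the sieve gives
\begin{equation}\label{model}
\sum_b\prod_i\nu_i^\flat(P,b)\gg Bm^{-2}(\log z)^{-nD}.
\end{equation}
Put $\eta(P,b)=\prod\nu_i-\prod\nu_i^\flat$. We shall prove that
\begin{equation}\label{var}
\text{the mean of }\Big(\sum_b\eta(P,b)\Big)^2\text{ is }O(B^2\mathcal L^{2r+2}/z).
\end{equation}
By \eqref{model} and Chebyshev's inequality, the proportion of $P$ which are primitive and have no suitable $b$ is then $O(m^4\mathcal L^{2r+3}/z)$. Summing over $m$ and $b_0$ proves the lemma.

In \eqref{var} the pairs with $|b-b'|=O(1)$ contribute $O(B\mathcal L^{2r})$. For the other pairs the $2r$ numbers $\vartheta_j-b$, $\vartheta_j-b'$ are pairwise non-conjugate. By telescoping, $\eta(P,b)\eta(P,b')$ is a sum of $r$ terms $(\nu_i-\nu_i^\flat)(P,b)\,\Psi(P)$. Here $\Psi=O(\mathcal L^{2r-1})$ depends only on the values of $P$ at the $2r-1$ points other than $\vartheta_i-b$.

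Interpolation gives a multiple $Q=B^{O(1)}$ of $m_1$ with the following property. For each $\xi\in Q\fd_i^{-n}$ there is $P_\xi\in m_1\Z[x]$ of degree less than $2D$, with coefficients $O(B^{O(1)}\|\xi\|)$, which takes the value $\xi$ at $\vartheta_i-b$ and vanishes at the other points. Replace $P$ by $P+P_\xi$ and average over the $\xi$ in a ball of radius $H/\mathcal L^{A'}$ in $k_i\otimes\mathbb R$. This leaves $\Psi$ unchanged, and for large $A'$ the boundary error is negligible. It remains to compare the means of $\nu_i$ and $\nu_i^\flat$ over $\xi$.

Here $P(\vartheta_i-b)+\xi$ runs over a residue class modulo $\mathfrak Q=Q\fm_i^{-1}$ in the ideal $\fm_i\fd_i^{-n}$, and $N\mathfrak Q=\mathcal L^{O(1)}$. Suppose first that $\fb_i$ is prime to $\mathfrak Q$. Mitsui's prime number theorem for convex sets \cite{Ka}, with Siegel's bound for exceptional zeros, shows that the mean of $\nu_i$ is
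\[
\rho_i^{-1}\prod_{\fp\mid\mathfrak Q}(1-1/N\fp)^{-1},
\]
with an error smaller than any power of $1/\mathcal L$. By the fundamental lemma the same holds for $\nu_i^\flat$, with the product restricted to primes above $p\leq z$. The difference is $O(\mathcal L/z)$.

If $\fb_i$ and $\mathfrak Q$ share a prime above some $p\leq z$, both means are negligible. They share a prime above some $p>z$ for a proportion $O(\log B/z)$ of the $P$, as one sees by varying the constant coefficient. This proves \eqref{var}.
\end{proof}

We can now prove \eqref{fields}. Choose $H$ large and $P$ satisfying \eqref{cheb}, and also \eqref{primes} with $(2C+r)A$ in place of $A$. Consider the differences $(\tau'-\vartheta')-(\tau''-\vartheta'')$, where $(\tau',\vartheta')$ and $(\tau'',\vartheta'')$ are distinct pairs consisting of a root of $P$ and a root of $\prod\Phi_i$. They are non-zero, since $P$ has group $S_n$ over $k_0$. Hence they are units at all but $O(\mathcal L)$ rational primes. We exclude these primes, those in $S$, and the divisors of the leading coefficient of $P$.

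For each condition $(\Phi_i,\sigma)$ choose a different remaining prime $p\leq\mathcal L^A$, and a prime $\mathfrak P\mid p$ of $\mathcal M$ whose Frobenius element extends $\sigma$. As $\sigma$ fixes $\tau$ and $\vartheta_i$, we can prescribe $b_0$ modulo $p^2$ so that $\mathfrak P$ divides $\tau+b_0-\vartheta_i$ exactly once. It then divides no other $\tau'+b_0-\vartheta'$. Applying \eqref{primes}, with $m$ the product of these primes, gives the required $b$.

\section{Intersections of two quadrics in $\bbP^4$}

\begin{theorem}\label{odd}
Let $X$ be as in \eqref{main}, with points over all completions of $\Q$. Then $X$ has a point over a number field of odd degree.
\end{theorem}

This implies \eqref{main}. Indeed, an intersection of two quadrics with a point of odd degree has a rational point, by the theorems of Amer--Brumer \cite{Br} and Springer. The rational points are then dense in the Brauer--Manin set \cite{SbSk}, which is here the set of all adelic points.

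Let $X$ be given by $q_0=q_1=0$ with $q_0$ non-degenerate. Let $f(t)=\det(tq_0-q_1)/\det q_0$ and $L=\Q[\theta]=\Q[t]/(f)=\prod_jL_j$, where the $L_j$ are fields. We may identify $\Q^5$ with $L$ in such a way that
\[
q_0(x)=\Tr(\delta x^2),\qquad q_1(x)=\Tr(\delta\theta x^2),\qquad\delta\in L^\times.
\]
The discriminant of the form $\theta q_0-q_1$ of rank $4$ is $\varepsilon=(\varepsilon_j)=\det(q_0)\,\delta f'(\theta)$. By \cite[3.37]{Wi}, the group $\Br X/\Br\Q$ has order $2^{\max(0,\mu-\mu'-1)}$. Here $\mu$ is the number of non-square $\varepsilon_j$, and $\mu'$ is the dimension of the span of the norms $N\varepsilon_j$ in $\Q^\times/\Q^{\times2}$.

If some $\varepsilon_j$ is a square, then $X$ has Picard rank at least two. It then contains a conic or is birational to a del Pezzo surface of degree at least $5$. In the first case $X(\Q)\neq\emptyset$ by Salberger's theorem \cite[1.5]{Sb2}, and in the second case this is classical. We may thus assume that no $\varepsilon_j$ is a square, so that
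\begin{equation}\label{indep}
\text{the only relation among the $N\varepsilon_j$ in $\Q^\times/\Q^{\times2}$ is $\textstyle\prod_jN\varepsilon_j=1$.}
\end{equation}

Let $u$ be an invertible element of $L\otimes k$, for a field $k\supset\Q$, and put $u^*=1/(\delta f'(\theta)u)$. Since $\Tr(\theta^l/f'(\theta))=0$ for $0\leq l\leq3$, the planes
\[
\Pi_1=\langle u,\theta u\rangle,\qquad\Pi_2=\langle u^*,\theta u^*\rangle
\]
are orthogonal for both $q_0$ and $q_1$. Using these bases, put
\[
g_1(t)=-\det(tq_0-q_1)|_{\Pi_1},\qquad g_2(t)=-N(u)^2\det(tq_0-q_1)|_{\Pi_2}.
\]
We regard them as binary quadratic forms, so that $t=\infty$ may be a root. Let $\theta_i,\delta_i,u_i$ ($1\leq i\leq5$) be the components over $\bar k$, and put $w_i=\delta_iu_i^2$. The Cauchy--Binet formula gives
\begin{equation}\label{cb}
g_1(t)=-\sum_{i<l}w_iw_l(\theta_i-\theta_l)^2(t-\theta_i)(t-\theta_l).
\end{equation}
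The same formula with $w_i^*=1/(f'(\theta_i)^2w_i)$ in place of $w_i$ gives $g_2/N(u)^2$. So the coefficients of $g_1$ and $g_2$ are forms in $u$ of degrees $4$ and $6$. Comparing the two formulas term by term at $t=\theta_i$, one finds
\begin{equation}\label{dual}
N(\delta)\disc(f)\,g_2(\theta)=\delta f'(\theta)u^2g_1(\theta).
\end{equation}
Define forms $d_1,I,d_2$ in $u$, of degrees $8,10,12$, by $\disc(g_1+xg_2)=d_1+2Ix+d_2x^2$. Then $I^2-d_1d_2=4R$, where $R$ is the resultant of $g_1$ and $g_2$. Put $R_j=N_{L_j/\Q}\,g_1(\theta)$ and $\Phi=N(u)d_1d_2R$.

Whenever $ug_1(\theta)\neq0$, let $C_u$ be the section of $X$ by the hyperplane $q_0$-orthogonal to $ug_1(\theta)$. By \eqref{dual} and the trace relations above, this hyperplane contains $\Pi_1$ and $\Pi_2$ when $u$ is invertible. It is then their direct sum, since a non-zero common vector would force $g_1=0$. For every $u$, the determinant of the pencil on the hyperplane is proportional to $\sum_iw_ig_1(\theta_i)^2f(t)/(t-\theta_i)$. Evaluating at the $\theta_i$ shows that it is proportional to $g_1g_2$.

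\begin{lemma}\label{geom}
\begin{itemize}
\item[(i)] The forms $u_i$, $g_1(\theta_i)$, $d_1$, $d_2$ are absolutely irreducible and pairwise non-proportional, and $R$ is a non-zero constant multiple of $\prod R_j$.
\item[(ii)] The curve $C_u$ is smooth if $d_1d_2R\neq0$.
\item[(iii)] If $d_i$ is the only form in (i) which vanishes at $u$, then $C_u$ is geometrically integral and $g_i$ is the square of a linear form over $k$.
\item[(iv)] If $g_1(\theta_i)$ is the only one, then $C_u$ is a union of two smooth conics, each with field of definition $k(\sqrt{\varepsilon(\theta_i)})$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $m_l=\sum w_i\theta_i^l$ for $0\leq l\leq3$. Then $g_1=(tm_1-m_2)^2-(tm_0-m_1)(tm_2-m_3)$. As a polynomial in the $m_l$, $g_1(\theta_i)$ is a quadratic form of rank $3$ and $d_1$ is the discriminant of a binary cubic. Both are irreducible. The $m_l$ remain independent on each hyperplane $w_i=0$. So on either hypersurface in $w$-space, $w_i$ has a simple zero along a divisor on which the other coordinates do not vanish. The $w_i$ are thus independent modulo squares there, and the two forms are irreducible in $u$.

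By symmetry, $d_2$ is irreducible where $N(u)\neq0$. At $u_i=0$ the form $g_2$ is a multiple of $(t-\theta_i)\sum_{l\neq i}w_l^*(\theta_i-\theta_l)^2(t-\theta_l)$, which in general has distinct roots. So $u_i\nmid d_2$, and $d_2$ is irreducible.

Let $u$ be invertible with $g_1\neq0$. A member of the pencil which has rank at most $2$ on the hyperplane is singular. Hence a common root of $g_1$ and $g_2$ is a root of $f$, and $R\neq0$. By \eqref{dual} each $g_1(\theta_i)$ divides $R$. These five forms are distinct, since $u_i$ is the only variable missing from $g_1(\theta_i)$. Comparing degrees gives (i).

In (ii) the determinant $g_1g_2$ is separable. In (iii) and (iv) it has one double root $t_0$ and two simple roots. By Segre's classification of pencils, $C_u$ is then an integral nodal curve if the member at $t_0$ has rank $3$, and a pair of smooth conics if it has rank $2$.

In (iii) we have $f(t_0)\neq0$, so the rank is $3$. The member at $t_0$ then has rank one on $\Pi_i$, and its kernel is isotropic for the whole pencil because the root is double. In a basis containing a vector of this kernel, $g_i$ is visibly a square. In (iv) we have $t_0=\theta_i$, and the hyperplane contains the vertex of the corresponding cone. As the root is double, the hyperplane is tangent to the cone. It cuts out one plane from each of the two rulings.
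\end{proof}

If $\Phi(u)\neq0$, consider the $2$-isogenous elliptic curves
\[
E_u\colon y^2=x(x^2-2Ix+d_1d_2),\qquad E'_u\colon y^2=x(x^2+4Ix+16R).
\]
The curve $C_u$ maps to the curve $y^2=g_1g_2$ and has the same Jacobian \cite{AK}. The substitution $\xi=y/g_2$ transforms the latter curve into $\eta^2=d_1-2I\xi^2+d_2\xi^4$. This is the torsor under $E'_u$ attached to $d_1$ in descent by $2$-isogeny. In particular $C_u$ is a torsor under $E'_u$, of order dividing $4$.

Over a local field $k$, let $W^+$ and $W^-$ be the images of $E_u(k)$ and $E'_u(k)$ in $k^\times/k^{\times2}$ under the descent maps $(x,y)\mapsto x$. They are orthogonal complements for the Hilbert symbol, and $d_1,d_2\in W^+$ if $C_u(k)\neq\emptyset$. For an integral equation in odd residue characteristic one has the standard description:
\begin{equation}\label{local}
\begin{array}{ll}
W^+=W^-=\text{the classes of units}&\text{if }v(d_1d_2)=v(R)=0,\\
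W^-=1&\text{if $v(d_1d_2)$ is odd and }v(R)=0,\\
W^+=1&\text{if $v(R)$ is odd and }v(d_1d_2)=0.
\end{array}
\end{equation}
Finally, let $\cA_j(u)\in\Br k$ be the corestriction from $L_j\otimes k$ of the symbol $(\varepsilon_j,g_1(\theta))$.

\begin{lemma}\label{sum}
If $\Phi(u)\neq0$ and $C_u(k)\neq\emptyset$, then $\sum_j\cA_j(u)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal C\in\Br k(t)$ be the class of the even Clifford algebra of $tq_0-q_1$. It has residue $\varepsilon$ at $f=0$ and is unramified elsewhere on $\bbP^1_k$. Apply the reciprocity law on $\bbP^1_k$ to $\mathcal C\cup(g_1)\in H^3(k(t),\Z/2)$. It shows that $\sum\cA_j(u)$ is the sum of the corestrictions of the values of $\mathcal C$ at the roots of $g_1$. At such a root the quadric meets the hyperplane in a cone. It contains the line joining the vertex of this cone to a point of $C_u(k)$, so its even Clifford algebra splits.
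\end{proof}

\begin{lemma}\label{loc}
For each place $p$ of $\Q$ there is $u\in L\otimes\Q_p$ with $\Phi(u)\neq0$ and $C_u(\Q_p)\neq\emptyset$. For all large primes $p$ we can choose $u$ so that, in addition, $g_1/p$ and $g_2/p$ are integral, and $g_1(\theta)/p$, $d_1/p^2$, $d_2/p^2$ and $R/p^5$ are units.
\end{lemma}

\begin{proof}
Take a point of $X(\Q_p)$ represented by an invertible $x$. The equations of $X$ say that $\delta f'(\theta)x^2=h(\theta)$ with $\deg h\leq2$. Choose $a$ with $f(a)h(a)\neq0$ and put $u=x/(\theta-a)$. Then $g_1=(h(a)/f(a))^2(t-a)^2\neq0$ and $x\in C_u$. In coordinates on $\Pi_1\oplus\Pi_2$, the differentials with respect to $u$ of the two equations of $C_u$ at $x$ are those of $m_2-2am_1+a^2m_0$ and $m_3-2am_2+a^2m_1$. They are independent, so the total space of the family is smooth at $(u,x)$. The first statement follows from the implicit function theorem.

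Let $p$ be large and fix $a_2\in\F_p$ with $f(a_2)\neq0$. The equation
\[
\delta f'(\theta)u^2=(\theta-a_2)/(\theta-a_1)
\]
in $(a_1,u)$ defines a geometrically irreducible curve over $\F_p$. By Weil's bound it has a solution with $a_1\neq a_2$ and $f(a_1)\neq0$. The residue theorem gives $m_l=\mu a_1^l$ for $l\leq3$, with $\mu=(a_2-a_1)/f(a_1)$. Choose $a_0\neq a_1,a_2$ with $f(a_0)\neq0$, and lift $\mu,a_0,a_1$ to $\Z_p$. By Hensel's lemma we can lift $u$ so that $m_l=\mu a_1^l+pa_0^l$.

Then $g_1/p$ is a unit times $(t-a_1)(t-a_0)$. By \eqref{dual}, $g_2/p$ reduces to a unit times $(t-a_2)(t-a_0)$. With \eqref{geom}(i) this gives the stated valuations. The reduction of $C_u$ has determinant $(t-a_0)^2(t-a_1)(t-a_2)$, so it is geometrically integral as in \eqref{geom}(iii). Hence $C_u(\Q_p)\neq\emptyset$.
\end{proof}

We call the second kind of local point \emph{special}. At a special point $\cA_j(u)=(N\varepsilon_j,p)$. Applying \eqref{local} to $g_1/p$ and $g_2/p$, we also see that $W^+=1$ over each extension of $\Q_p$ of odd degree.

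\medskip
\emph{Choice of local points.} Let $S_0$ be a finite set of places containing $\infty$, $2$ and $3$. We take it so large that for $p\notin S_0$ there are $u\in\Z_p[\theta]$ with $\Phi(u)$ a unit, and that all such $u$ have $C_u(\Q_p)\neq\emptyset$ and $\cA_j(u)=0$. Choose $u_p$ as in \eqref{loc} for $p\in S_0$.

Only finitely many classes $\alpha\neq1$ in $\Q^\times/\Q^{\times2}$ become squares in $L_1(\sqrt{\varepsilon_1})$. For each of them add to $S_0$ a large prime $p$ at which $\alpha$ is not a square, together with a special point $u_p$. By \eqref{sum}, the numbers $\sum_{p\in S_0}\inv_p\cA_j(u_p)$ have sum zero as $j$ varies. By \eqref{indep}, we can add one more prime with a special point so that
\begin{equation}\label{inv}
\sum_{p\in S_0}\inv_p\cA_j(u_p)=0\qquad\text{for each }j.
\end{equation}

\emph{Choice of a pencil.} Take a general $u'\in L$, integral outside $S_0$, whose image in $\bbP(L)$ is close to that of each $u_p$. The projection from $u'$ of each geometric component of $\Phi=0$ has the full symmetric group as monodromy group. By Hilbert's irreducibility theorem with weak approximation \cite{Ek}, there is $u''\in L$ such that the line $u=su'+u''$ has the following properties. The polynomial $\Phi(s)$ is separable. The polynomials $d_1(s)$ and $d_2(s)$ over $\Q$, and the quartic $g_1(\theta)$ over each $L_j$, have symmetric Galois groups. At each $p\notin S_0$ dividing $\Phi(u')$, the element $u''$ is integral and $\Phi(u'')$ is a unit.

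We now index everything by $s$. For each prime $p$ there is $s_p\in\Q_p$ with $C_{s_p}$ smooth and $C_{s_p}(\Q_p)\neq\emptyset$. We take it close to $u_p$ in $\bbP(L)$ if $p\in S_0$, and with all $\cA_j(s_p)=0$ otherwise. All large real $s$ are close to $u_\infty$.

Let $k_1,k_2$ and $K_j\supset L_j$ be the fields generated by roots of the irreducible polynomials $d_1,d_2$ and $R_j$. The extensions $k_i/\Q$ and $K_j/L_j$ have no quadratic subextensions. By \eqref{geom}(iii) and \eqref{dual},
\begin{equation}\label{res}
R_j\text{ is a square in }k_1,\qquad R_j\cdot N\varepsilon_j\text{ is a square in }k_2.
\end{equation}
The resultant $R$ is also a square in $k_1$. So the constant in \eqref{geom}(i) is a rational square.

One more local condition will ensure modularity. Over $\bar\Q(s)$ the curve $E_s$ has twenty fibres of type $I_1$, twenty of type $I_2$ and no other bad fibres. A $3$-isogenous curve would have fibres $I_3$ and $I_6$. This is impossible, since the degree of the discriminant is an isogeny invariant over $\bar\Q(s)$. So the monodromy group on $E_s[3]$ is irreducible and contains a transvection, and hence equals $\SL_2(\F_3)$. By the theorems of Hilbert and Chebotarev, we may choose $p_0\notin S_0$ and $s_{p_0}$ so that $E_{s_{p_0}}$ has good reduction and Frobenius acts on its $3$-torsion as an element of order $4$ in $\SL_2(\F_3)$.

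\medskip
\emph{Choice of a field.} The polynomials $d_1,d_2,R_j$ have total degree $40$. Put $n=81$, and let $k_0$ be a Galois field containing their roots and all the $\sqrt{\varepsilon_j}$. Let $S$ contain $p_0$, the primes in $S_0$ and the primes required in \S3. Enlarge it so that the leading coefficients of our polynomials are $S$-units, and so that \eqref{res} and the description of the fibres in \eqref{geom} remain valid modulo each prime outside $S$.

Substitute $s_0+Ns$ for $s$, where $s_0$ is an $S$-integer close to each $s_p$, $p\in S$, and $N$ is a high power of $\prod_{p\in S}p$. Then no root of $d_1d_2R$ is integral at any prime above $S$. Moreover, let $p\in S$, let $[k:\Q_p]\leq n$ and let $s\in k$ be integral. Then $C_s(k)\neq\emptyset$. The groups $W^\pm$, the square classes of $d_1,d_2,R_j$, the classes $\cA_j$ and the module $E_s[3]$ are all those of the chosen local point. Choose $B_0$ so that the same holds for real $s>B_0$.

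Let $F=\Q(\tau)$ be given by \eqref{fields} for the monic multiples of $d_1,d_2,R_j$. Let $S_F$ be the set of its places above $S\cup\{\infty\}$. We only consider $s=\tau+b$ as in \eqref{fields}(i), so the local data at $S_F$ do not depend on $b$. Neither, therefore, do the groups
\begin{align*}
V^+&=\Big\{\alpha\in V:\ \alpha\in W_v^+\text{ for }v\in S_F,\ \ \sum_{v\in S_F}(\alpha,R_j(s))_v=0\text{ for all }j\Big\},\\
V^-&=\Big\{y=\alpha\prod_jR_j^{e_j}:\ \alpha\in V,\ e_j\in\F_2,\ \ y(s)\in W_v^-\text{ for }v\in S_F\Big\}.
\end{align*}
Here Hilbert symbols are written additively, and the elements of $V^-$ are polynomials modulo squares. We have $R\in V^-$.

\begin{claim}\label{detect}
The group $V^+$ injects into the square classes of $FK_1(\sqrt{\varepsilon_1})$. The group $V^-/\langle R\rangle$ injects into the product of the square classes of $Fk_1$ and $Fk_2$ under
\[
y\mapsto(y_1,y_2)=\Big(\alpha,\ \alpha\prod_j(N\varepsilon_j)^{e_j}\Big)\in V\times V.
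\]
\end{claim}

\begin{proof}
By linear disjointness, a class in $V$ which becomes a square in $FK$, where $K\subset k_0$, is represented by a rational number which is a square in $K$. So $V$ injects into the square classes of $Fk_i$, and the second statement follows from \eqref{indep}.

Let $\alpha\in V^+$ be represented by a rational number which is a square in $K_1(\sqrt{\varepsilon_1})$. Then $\alpha$ or $\alpha\varepsilon_1$ is a square in $K_1$, and hence in $L_1$. If $\alpha\neq1$, it is a non-square at a prime $p$ carrying a special point. At a place $v\mid p$ of odd local degree it remains a non-square, whereas $W_v^+=1$. This is a contradiction.
\end{proof}

By \eqref{detect}, we can choose conditions $(R_1,\sigma)$ with $\sigma$ fixing $\sqrt{\varepsilon_1}$, such that the characters $\alpha\mapsto\chi_\alpha(\sigma)$ form a basis of the dual of $V^+$. We can also choose conditions $(d_i,\sigma)$ such that the characters $y\mapsto\chi_{y_i}(\sigma)$ form a basis of the dual of $V^-/\langle R\rangle$. Apply \eqref{fields} to this list, and write $s=\tau+b$, $C=C_s$, $E=E_s$, $E'=E'_s$.

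Outside $S$, each of $d_i(s)$ and $R_j(s)$ has simple zeros at the primes coming from the list, which we call auxiliary, and at one further prime $\fp_i$, respectively $\fq_j$. Their poles have even order. At all primes outside $S$ other than these zeros, $C$ and $E$ have good reduction.

\begin{claim}\label{els}
The curve $C$ has points over all completions of $F$.
\end{claim}

\begin{proof}
This holds at $S_F$ by construction. Outside $S_F$, \eqref{geom} and Hensel's lemma reduce us to showing that $\varepsilon_j$ is a square at each zero $w$ of $R_j(s)$. Here the residue is taken at the prime of $FL_j$ above $w$ which divides $g_1(\theta)$. This is equivalent to $\inv_w\cA_j(s)=0$, and it holds at the auxiliary primes by their choice. The invariants of $\cA_j(s)$ at $S_F$ have sum zero by \eqref{inv}, and they vanish at the other primes not dividing $R_j(s)$. The reciprocity law now gives $\inv_{\fq_j}\cA_j(s)=0$.
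\end{proof}

Let $\Sel^\pm\subset F^\times/F^{\times2}$ be the Selmer groups defined by the local conditions $W^\pm_v$.

\begin{claim}\label{selmer}
We have $\Sel^+=\langle d_1(s),d_2(s)\rangle$ and $\Sel^-=\langle R(s)\rangle$.
\end{claim}

\begin{proof}
The indicated classes belong to these groups, by \eqref{els} and the torsion points. By \eqref{local}, an element of $\Sel^+$ is a local square at the zeros of $R(s)$ outside $S_F$, and can have odd valuation outside $S_F$ only at the zeros of $d_1(s)d_2(s)$. For $\Sel^-$ the roles are reversed. We write $\alpha(w)\in\F_2$ for the quadratic residue symbol at $w$ of a class of even valuation.

Let $x\in\Sel^+$. After multiplying by $d_1(s)$ or $d_2(s)$ if necessary, it has even valuation at $\fp_1$ and $\fp_2$. For $y\in V^-$, the product formula for $(x,y(s))$ and \eqref{res} give
\[
\sum_{i=1,2}\ \sum_{w\mid d_i(s)\text{ auxiliary}}v_w(x)\,y_i(w)=0.
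\]
The characters $y\mapsto y_i(w)$ are independent, so all these valuations are even and $x\in V$. The product formula for $(x,R_j(s))$ shows that $x\in V^+$. Since $x(w)=0$ at the auxiliary zeros of $R_1(s)$, we conclude that $x=1$.

Now write an element of $\Sel^-$ as $\gamma\prod R_j(s)^{e_j}$, where $\gamma$ has even valuation at each $\fq_j$. For $\alpha\in V^+$, the definition of $V^+$ gives $\sum_{w\mid R_j(s)}\alpha(w)=0$, the sum being over the zeros outside $S_F$. The product formula for the symbol of $\alpha$ with our element therefore reduces to
\[
\sum_{w\mid R_1(s)\text{ auxiliary}}v_w(\gamma)\,\alpha(w)=0.
\]
By independence, $\gamma\in V$. So our element is $y(s)$ for some $y\in V^-$. It is a square at the auxiliary zeros of $d_1(s)d_2(s)$, and hence $y\in\langle R\rangle$.
\end{proof}

We now verify the hypotheses of \eqref{conv} for $E$. The quantities called $b$ and $\Delta$ there are $d_1(s)d_2(s)$ and $16R(s)$.

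The module $E[3]$ is irreducible, as one sees at a place of odd degree above $p_0$. Inertia at $\fq_1$ acts on it by a transvection, so the image of Galois contains $\SL_2(\F_3)$. An elliptic curve over a totally real field whose $3$-torsion is absolutely irreducible over $F(\zeta_3)$ is modular \cite[Theorem 3]{FLS}. This gives (i).

The map $x\mapsto\bar x$ from $\Sel(E)$ to $\Sel^+$ has kernel $\Sel^-/\langle R(s)\rangle=0$. Its image is the kernel of an alternating pairing \cite{Cs} and contains $d_1(s)d_2(s)$. As $\Sel^+$ has dimension two, the map is bijective. This gives (ii), with $\bar c=\chi_{d_2(s)}$.

The characters $\chi_\Delta$ and $\chi_b$ are independent, by their ramification at $\fq_1$ and $\fp_1$. At these two primes $E$ has reduction of types $I_1$ and $I_2$. The toric line in the Tate module reduces to $\langle T\rangle$ at $\fq_1$, and to a different line at $\fp_1$. In a basis taken from the two lines, the inertia groups have images $\left(\begin{smallmatrix}1&\Z_2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2\Z_2&1\end{smallmatrix}\right)$. These generate topologically the stabiliser of $T$ in $\SL_2(\Z_2)$, which contains $-1$. A character of the $2$-adic image which is unramified at $\fq_1$ and $\fp_1$ thus factors through the determinant, and so is unramified at $\fp_2$. But $\bar c$ is unramified at $\fq_1$ and $\fp_1$ and ramified at $\fp_2$. This gives (iii).

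By \eqref{conv}, $E(F)$ maps onto $\Sel(E)$ and hence onto $\Sel^+$. Therefore $\Sh(E/F)[2]=0$ and the map $\Sh(E'/F)\to\Sh(E/F)$ is injective. So $\Sh(E'/F)$ has no $2$-primary part. By \eqref{els}, $C$ defines an element of this group of order dividing $4$. Hence $C(F)\neq\emptyset$, and \eqref{odd} and \eqref{main} are proved.

\section{Intersections of two quadrics in $\bbP^n$, $n\geq5$}

We deduce \eqref{main5} by the usual fibration argument (compare \cite{Wi}, \cite{Sb2}). Let $X\subset\bbP^n_\Q$ have points everywhere locally, and take a general pencil of hyperplane sections. All its members are geometrically integral. By the Lang--Weil estimate and Hensel's lemma, there is a finite set $S$ of places outside which every member has local points. For $p\in S$, the members with a $\Q_p$-point include a non-empty open subset of $\bbP^1(\Q_p)$. By \cite{Ek}, each Hilbert subset of $\bbP^1(\Q)$ thus contains a smooth member with points everywhere locally. By induction we may assume that $n=5$.

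Over $\bar\Q$, write $X$ as $\sum x_i^2=\sum\theta_ix_i^2=0$. The quintic of the section $\sum a_ix_i=0$ is
\[
\sum_ia_i^2\prod_{l\neq i}(t-\theta_l).
\]
It is irreducible in $(a,t)$, being a quadratic form of rank $6$ in $a$ with coprime coefficients. By Bertini's theorem it stays irreducible on a general pencil. We may therefore choose a smooth, everywhere locally soluble section with irreducible quintic. Its Brauer group is reduced to the constants by \cite[3.37]{Wi}, so it has a rational point by \eqref{main}.

\begin{thebibliography}{CSkS}
\small
\bibitem[AK]{AK} S. Y. An, S. Y. Kim, D. Marshall, S. Marshall, W. McCallum, A. Perlis, Jacobians of genus one curves, J. Number Theory 90 (2001).
\bibitem[BS]{BS} A. Bender, P. Swinnerton-Dyer, Solubility of certain pencils of curves of genus 1, and of the intersection of two quadrics in $\bbP^4$, Proc. London Math. Soc. 83 (2001).
\bibitem[BD]{BD} M. Bertolini, H. Darmon, Euler systems and Jochnowitz congruences, Amer. J. Math. 121 (1999).
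\bibitem[BSW]{BSW} M. Bhargava, A. Shankar, X. Wang, Squarefree values of polynomial discriminants II, arXiv:2207.05592.
\bibitem[Br]{Br} A. Brumer, Remarques sur les couples de formes quadratiques, C. R. Acad. Sci. Paris 286 (1978).
\bibitem[BT]{BT} A. Burungale, Y. Tian, A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem, arXiv:2611.11566.
\bibitem[Ca]{Ca} H. Carayol, Sur la mauvaise r\'eduction des courbes de Shimura, Compositio Math. 59 (1986).
\bibitem[Cs]{Cs} J. W. S. Cassels, Arithmetic on curves of genus 1, IV and VIII, J. reine angew. Math. 211 (1962) and 217 (1965).
\bibitem[Ch]{Ch} C. Chevalley, Deux th\'eor\`emes d'arithm\'etique, J. Math. Soc. Japan 3 (1951).
\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces I, II, J. reine angew. Math. 373, 374 (1987).
\bibitem[CSk]{CSk} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.
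\bibitem[CSkS]{CSkS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, P. Swinnerton-Dyer, Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points, Invent. Math. 134 (1998).
\bibitem[CV]{CV} C. Cornut, V. Vatsal, CM points and quaternion algebras, Doc. Math. 10 (2005).
\bibitem[DD]{DD} T. Dokchitser, V. Dokchitser, Root numbers and parity of ranks of elliptic curves, J. reine angew. Math. 658 (2011).
\bibitem[Ek]{Ek} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.
\bibitem[FLS]{FLS} N. Freitas, B. Le Hung, S. Siksek, Elliptic curves over real quadratic fields are modular, Invent. Math. 201 (2015).
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$, Ann. of Math. 142 (1995).
\bibitem[HB]{HB} D. R. Heath-Brown, Zeros of pairs of quadratic forms, J. reine angew. Math. 739 (2018).
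\bibitem[HSV]{HSV} W. Ho, A. Shankar, I. Varma, Odd degree number fields with odd class number, Duke Math. J. 167 (2018); arXiv:1603.06269.
\bibitem[Ka]{Ka} W. Kai, Notes on Mitsui's prime number theorem with Siegel zeros, arXiv:2209.11816.
\bibitem[LS]{LS} R. Lemke Oliver, A. Smith, Faithful Artin induction and the Chebotarev density theorem, arXiv:2405.08383.
\bibitem[MR]{MR} B. Mazur, K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010).
\bibitem[MS]{MS} A. Morgan, A. Skorobogatov, Hasse principle for intersections of two quadrics via Kummer surfaces, arXiv:2407.16459.
\bibitem[OS]{OS} K. Ono, C. Skinner, Non-vanishing of quadratic twists of modular $L$-functions, Invent. Math. 134 (1998).
\bibitem[OA]{OA} OpenAI, A pointwise 2-converse for elliptic curves with rational two-torsion; The Selmer converse for elliptic curves at every prime, preprints (2026), github.com/openai/math.
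\bibitem[P6]{P6} Intersections of two quadrics in $\mathbf P^5$ and $\mathbf P^6$, preprint, arXiv:2612.12782.
\bibitem[Sb1]{Sb1} P. Salberger, Zero-cycles on rational surfaces over number fields, Invent. Math. 91 (1988).
\bibitem[Sb2]{Sb2} P. Salberger, On the arithmetic of intersections of two quadrics containing a conic, arXiv:2305.02289.
\bibitem[SbSk]{SbSk} P. Salberger, A. Skorobogatov, Weak approximation for surfaces defined by two quadratic forms, Duke Math. J. 63 (1991).
\bibitem[SS]{SS} A. Skorobogatov, E. Sofos, Schinzel Hypothesis on average and rational points, Invent. Math. 231 (2023).
\bibitem[SD]{SD} P. Swinnerton-Dyer, Rational points on certain intersections of two quadrics, in: Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.
\bibitem[Ta]{Ta} R. Taylor, On Galois representations associated to Hilbert modular forms, Invent. Math. 98 (1989).
\bibitem[Wi]{Wi} O. Wittenberg, Intersections de deux quadriques et pinceaux de courbes de genre 1, Lecture Notes in Math. 1901, Springer, 2007.
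\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang, W. Zhang, The Gross--Zagier formula on Shimura curves, Ann. of Math. Studies 184, Princeton, 2013.
\bibitem[Zh]{Zh} S.-W. Zhang, Heights of Heegner points on Shimura curves, Ann. of Math. 153 (2001).
\end{thebibliography}

\end{document}
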